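\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\p}{\partial}

\title{Nonexistence of the inviscid limit for the multi-dimensional Burgers equation with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the vanishing viscosity limit of the Burgers system
$\p_tu+u\cdot\nabla u=\nu\Delta u$ in $\R^d$. For gradient initial velocities this limit exists by the Hopf--Cole formula. We prove that in every dimension $d\ge3$ there is a smooth, compactly supported initial velocity for which it does not exist, even in the sense of distributions. There is no force and no boundary, and the initial velocity does not depend on $\nu$. Moreover, no sequence of viscosities chosen in advance gives convergence for all such data. The proof combines an exact reduction to one space dimension with the probabilistic representation of the solution.
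\end{abstract}

\noindent\textbf{AMS subject classifications.} 35Q35, 35B25, 35L67, 60H30.

\noindent\textbf{Keywords.} Multi-dimensional Burgers equation, vanishing viscosity, lack of selection, zero-noise limit.

\section{Introduction}

Consider the Burgers system in $\R^d$:
\begin{equation}\label{B}
\p_tu+u\cdot\nabla u=\nu\Delta u,\qquad t\ge0,\quad u(0)=\varphi,
\end{equation}
where $u=(u_1,\dots,u_d)$, $\nu>0$ and $\varphi\in C_b^\infty(\R^d;\R^d)$. This is the basic model of multi-dimensional Burgers turbulence (cf.\ \cite{BK}). It has a unique global bounded smooth solution $u^\nu$, which satisfies
\begin{equation}\label{FK}
u^\nu(t,x)=\E\varphi(X_t),\qquad
\dd X_s=-u^\nu(t-s,X_s)\dd s+\sqrt{2\nu}\dd W_s,\quad X_0=x,
\end{equation}
where $W$ is a Brownian motion. Implicit systems of this type were studied by Freidlin \cite{Fr}. Zhang \cite{Zh} wrote them as closed stochastic functional equations, allowed L\'evy noise, and proved global solvability in the subcritical case. For the critical fractional viscosity, see \cite{KNS,Zh2}.

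In these works the viscosity is fixed. Turbulence concerns the regime $\nu\to0$, where the first question is whether $u^\nu$ has a limit. It does if $d=1$ or if $\varphi$ is a gradient, by the Hopf--Cole formula \cite{Ho}, and most of the theory reviewed in \cite{BK} is set in this class. Vanishing viscosity limits also exist for scalar conservation laws in any dimension \cite{Kr}, and for strictly hyperbolic systems in one dimension with small total variation, conservative or not \cite{BB}. For general $\varphi$, system \eqref{B} is not in conservation form. After the first shock the inviscid equation has no distributional meaning, and vanishing viscosity is the natural candidate for defining the flow. As far as we know, it has been an open question whether this limit exists for all smooth data.

In this paper we show that the answer is negative for $d\ge3$. Theorem~\ref{main} below gives a datum $\varphi\in C_c^\infty(\R^d;\R^d)$, a time interval $I$, a smooth compactly supported field $\Psi$ and two sequences $\nu_k',\nu_k''\to0$ such that
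\[
\int_{\R^d}\bigl(u^{\nu_k'}-u^{\nu_k''}\bigr)(t,x)\cdot\Psi(t,x)\dd x\ge1
\qquad\text{for all }t\in I\text{ and all }k .
\]
Both sequences can be taken from any sequence of viscosities prescribed beforehand.

The closest negative results that we know start from rough input. Bressan \cite{Br} proved ill-posedness for a hyperbolic system in two dimensions with bounded discontinuous data. Colombo, Crippa and Sorella \cite{CCS} and Huysmans and Titi \cite{HT} proved that vanishing diffusivity need not select a limit for a passive scalar carried by a prescribed rough velocity. The Navier--Stokes examples in \cite{BCCDS} use forces depending on $\nu$. For the one-dimensional Burgers equation, Eyink and Drivas \cite{ED} showed that the trajectories in \eqref{FK} can remain random in the limit, although $u^\nu$ converges. From \cite{CCS,HT} we borrow the general plan of making the outcome alternate along a sequence of viscosities. In our problem, however, the equation itself has to produce the singular structure from one smooth datum.

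The main idea is as follows. We superpose a plane wave on a linear shear flow, a device that is classical for the Navier--Stokes equations (cf.\ \cite{CC}). The shear tilts the wave fronts, so a compression can turn into an expansion at a prescribed time. We use this effect twice.

At time $1$, an interval of particles is focused exactly to a point and then released. Any viscosity, however small, mixes this interval. A signal of size $\pm\delta$ placed in one part of it therefore spreads to the rest. But an arbitrarily small change of the datum stops the focusing of the part that carries the signal, and then the signal does not spread.

At time $2$, two shocks are tuned to meet just as they open into rarefaction waves. A signal $+\delta$ makes them merge earlier, and the state between them is lost. A signal $-\delta$ keeps them apart, and this state survives. Thus the limit records the sign of the signal, with an amplitude independent of $\delta$.

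We now cut off the signal by a perturbation too small to be noticed at the current viscosity, and plant a much weaker signal of the opposite sign. Repeating this gives the datum.

Section 2 contains the reduction to one dimension. The mixing at time $1$ is proved in Section 3, and the amplification at time $2$ in Section 4. In Section 5 we pass to compactly supported data and prove the main theorem.

Throughout, $0<\nu\le1$ and $0\le t\le3$. The letter $C$ denotes a positive constant that is independent of $\nu$ and may change from line to line. We write $o(1)$ for a quantity that tends to zero as $\nu\to0$ with the initial values fixed, uniformly in the variables under consideration.

\section{Plane waves on a shear flow: Reduction to one dimension}

\subsection{General facts about passive scalars}

Let $\sigma(t):=1+t^2+t^4$. For $v\in C_b^\infty([0,3]\times\R)$, set
\[
\D:=\p_t+v\,\p_y-\nu\sigma(t)\p_y^2 .
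\]
A smooth function $\phi$ with bounded $\p_y\phi$ and $\D\phi=0$ is called a \emph{passive scalar}. We use the following standard facts.

\begin{itemize}
\item[(P1)] The \emph{backward diffusion} $(Y_s)_{s\le t}$ from $(t,y)$ starts at $Y_t=y$ and runs backward in time, with drift $-v$ and variance rate $2\nu\sigma$. By It\^o's formula, $\phi(s,Y_s)$ is a martingale as $s$ decreases, and
\begin{equation}\label{mart}
\phi(t,y)=\E\phi(s,Y_s),\qquad
\E|\phi(s,Y_s)-\phi(t,y)|^2\le C\nu\int_s^t\|\p_y\phi(r)\|_\infty^2\dd r .
\end{equation}
In particular, linear inequalities between passive scalars are preserved.
\item[(P2)] The function $\p_y\phi$ solves the forward Kolmogorov equation. Hence monotonicity in $y$ and the limits at $\pm\infty$ are preserved, and the total variation does not increase. If $\phi$ increases from $0$ to $1$, then $\p_y\phi\dd y$ is the law of a forward diffusion with drift $v$.
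\item[(P3)] If $\phi(0)\in C_b^\infty$, then $\|\p_y\phi\|_\infty\le C/\nu$, where $C$ depends only on $\phi(0)$ and $\|v\|_\infty$. This is the usual gradient estimate in the variables $(t/\nu,y/\nu)$.
\end{itemize}

\subsection{The reduced system}

Consider the following system for $w=(w_1,w_2,w_3)$:
\begin{equation}\label{red}
\p_tw+v\,\p_yw=\nu\sigma(t)\p_y^2w,\qquad v=w_1+2tw_2+3t^2w_3 .
\end{equation}
For $w(0)\in C_b^\infty(\R;\R^3)$ it has a unique bounded smooth solution, and $\|w(t)\|_\infty\le\|w(0)\|_\infty$; see \cite{LSU} or \cite[Theorem 4.2]{Zh}. Let $\hat w$ be another solution. Subtracting the equations and using (P3), we get
\begin{equation}\label{stab}
\|\hat w(t)-w(t)\|_\infty\le e^{C/\nu}\|\hat w(0)-w(0)\|_\infty,
\end{equation}
where $C$ depends only on $w(0)$.

\begin{lemma}\label{plane}
Let $w$ solve \eqref{red}, and evaluate it at $y=x_1+tx_2+t^2x_3$. Define
\begin{equation}\label{uw}
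\tilde u_3:=w_3,\qquad \tilde u_2:=w_2-(x_3-t\tilde u_3),\qquad
\tilde u_1:=w_1-(x_2-t\tilde u_2).
\end{equation}
Then $\tilde u$ solves \eqref{B} in $\R^3$ with initial value $Ax+w(0,x_1)$, where $Ax:=(-x_2,-x_3,0)$.
\end{lemma}

\begin{proof}
Let $\mathcal L:=\p_t+\tilde u\cdot\nabla-\nu\Delta$. By \eqref{uw},
\[
\mathcal Ly=x_2+2tx_3+\tilde u_1+t\tilde u_2+t^2\tilde u_3=v .
\]
Since $|\nabla y|^2=\sigma$, it follows that $\mathcal Lw_j=0$. Moreover $\mathcal L(x_j-t\tilde u_j)=-t\mathcal L\tilde u_j$. Hence $\mathcal L\tilde u_3$, $\mathcal L\tilde u_2$ and $\mathcal L\tilde u_1$ vanish in turn.
\end{proof}

\subsection{A class of initial values}

Let $\rho\in(0,1/100)$ be an absolute constant, to be fixed in Section 4.1. Set
\[
t_0:=2-\rho,\qquad \omega:=\frac{\rho^2}{1000},\qquad
\tau_1(t):=\frac{(t-2)^2}{(t-1)^2},\qquad \tau_2(t):=(1+t)\tau_1(t),
\]
and
\[
K_i:=\tau_i(t_0)-\omega\in(0,1),\qquad \mu:=\tfrac12(K_1+K_2)\in(\omega,3\rho^2).
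\]
The polynomials
\[
P_0(t):=(t-1)^2,\qquad Q(t):=(t-1)^2(t-2),\qquad P_i:=P_0\,(\tau_i-K_i),\quad i=1,2,
\]
form a basis of the polynomials of degree at most three. Indeed, $P_0,Q$ span those with a double root at $1$, and $P_0\tau_1,P_0\tau_2$ span those with a double root at $2$. The functions $\tau_i$ are at least $4$ on $[0,1)$ and decrease on $(1,2]$. Hence
\begin{equation}\label{pos}
P_1>0\quad\text{and}\quad P_2>0\quad\text{on }[0,t_0].
\end{equation}

We shall solve, for four bounded functions $b,h,f,g$, the system
\begin{equation}\label{sys}
\D b=\D h=\D f=\D g=0,\qquad v=P_0'b+Q'h+P_1'f+P_2'g .
\end{equation}
It is globally solvable for the same reason as \eqref{red}. We define $q$ by
\begin{equation}\label{id}
y=q+P_0(t)b+Q(t)h+P_1(t)f+P_2(t)g .
\end{equation}
Then $\D q=0$. If $w_j$ is the coefficient of $\zeta^j$ in
\begin{equation}\label{Pi}
\Pi(\zeta):=q+bP_0(\zeta)+hQ(\zeta)+fP_1(\zeta)+gP_2(\zeta),
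\end{equation}
then $w=(w_1,w_2,w_3)$ solves \eqref{red}. Below, $h$ is the signal, $f$ and $g$ describe the two shocks, and $q$ is used to switch off the focusing.

The initial values are given in terms of a label $\theta\in\R$. Fix a smooth function $F$ which equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$ and is strictly increasing in between. Put
\[
f_0(\theta):=F(\theta/\omega),\qquad g_0(\theta):=F\bigl((\theta-\mu)/\omega\bigr).
\]
Fix also a smooth nondecreasing function $b_0$ such that $|b_0|\le4$, $b_0(\theta)=\theta$ on $[-3,3]$, and $b_0'$ has compact support.

\begin{definition}
A triple $(z,q_0,h_0)$ is \emph{admissible} if:
\begin{itemize}
\item $z\in[-2,-1)$;
\item $q_0$ is smooth and nondecreasing, $\{q_0=0\}=[z,2]$, $q_0'>0$ for $|\theta|\ge3$, and $q_0'=1$ for large $|\theta|$;
\item $h_0$ is smooth, supported in $[-2,-1]$, and $\|h_0'\|_\infty<1/4$.
\end{itemize}
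It is \emph{neutral} if in addition $h_0=0$ on $[z,\infty)$.
\end{definition}

For an admissible triple, the function
\[
y_0:=q_0+b_0-2h_0+P_1(0)f_0+P_2(0)g_0
\]
satisfies $y_0'\ge q_0'+b_0'/2$, and the right-hand side has a positive lower bound. We solve \eqref{sys} with $\phi(0,y_0(\theta))=\phi_0(\theta)$ for $\phi=b,h,f,g$. By \eqref{id}, the same relation holds for $q$. We write $\bar f:=1-f$.

\begin{lemma}\label{basic}
The functions $b,q,f,g$ are nondecreasing in $y$. We have $|b|\le4$, $|h|\le1/4$ and $0\le g\le f\le1$, so $v$ is bounded by an absolute constant. Moreover, for some $c_0>0$ depending only on $\rho$,
\begin{equation}\label{grad}
\tfrac12(t-1)^2\p_yb+c_0\,\p_y(q+f+g)\le1,\qquad 0\le t\le t_0 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow from (P1) and (P2). The functions $b/4\pm h$ are also nondecreasing, so $|\p_yh|\le\p_yb/4$. Differentiate \eqref{id} in $y$ and use \eqref{pos} to obtain \eqref{grad}.
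\end{proof}

\section{The first focusing time: Mixing of a small signal}

In Sections 3 and 4 we fix a neutral triple $(z,q_0,\bar h_0)$ and a function $\beta\in C_c^\infty((z,-1))$ such that $0\le\beta\le1$ and $\beta=1$ on some open interval. We consider the triple $(z,q_0,h_0)$ with
\begin{equation}\label{signal}
h_0:=\bar h_0+\iota\delta\beta,\qquad \iota\in\{-1,+1\}.
\end{equation}
Here $0<\delta\le\rho^2/100$ is so small that this triple is admissible. The constants $C$ and $c_i$ may depend on $\rho,z,\beta$, but not on $\delta$. For a backward diffusion $Y$, let $\Theta:=y_0^{-1}(Y_0)$ be the label at which it ends. Finally, put
\[
\eps:=\nu^{1/3}.
\]
We shall see that mixing takes place where $|t-1|$ is of order $\eps$ and $|y|$ is of order $\eps^2$.

\subsection{Confinement and mixing}

\begin{lemma}\label{conf}
Let $S$ be a compact subset of $(z,0)$. If $t\le t_0$ and $b(t,y)\in S$, then
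\[
(|q|+f+g)(t,y)\le C\eps^2,\qquad |y|\le C\bigl(\eps^2+(t-1)^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\phi=q$ or $\phi=f+g$. On the set $\{b<0\}$ we compare $\phi$ with
\[
H:=\frac{\eps^2L(t)}{|b|},\qquad
L(t):=\exp\Bigl(C_1\int_0^t\frac{\eps\dd s}{(s-1)^2+\eps^2}\Bigr)\in[1,e^{\pi C_1}].
\]
At time $0$ we have $\phi\le0$ on this set. Also $H\ge\eps^2/4$, $H\to\infty$ as $b\uparrow0$, and $\limsup_{y\to-\infty}\phi\le0$ uniformly in $t$. Suppose that the inequality $\phi<H$ fails before or at time $t_0$. Then at a first point of contact we have $\D H\le0$ and
\[
\p_y\phi=\p_yH\ge\eps^2\,\p_yb/b^2 .
\]
By \eqref{grad}, at this point
\[
\frac{\p_yb}{|b|}\le\frac{C|b|}{(t-1)^2b^2+\eps^2}
\le C\min\Bigl\{\frac1{\eps|t-1|},\frac1{\eps^2}\Bigr\}.
\]
Since $\nu=\eps^3$, this gives
\[
\frac{\D H}{H}=\frac{L'}{L}-2\nu\sigma\frac{(\p_yb)^2}{b^2}
\ge\frac{(C_1-C)\eps}{(t-1)^2+\eps^2},
\]
where $C$ does not depend on $C_1$. For large $C_1$ we have a contradiction. Thus $q$ and $f+g$ are at most $C\eps^2/|b|$ on $\{b<0\}$.

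The same argument applies to $\phi=-q$ on $\{b>z\}$, with $b-z$ in place of $|b|$. It gives $-q\le C\eps^2/(b-z)$. This proves the first estimate, and the second follows from \eqref{id}.
\end{proof}

\begin{lemma}\label{mix}
There is $c_1>0$ such that the following holds for all small $\nu$. If $b(t_0,y)\in[-1,-\rho^2/32]$, then the backward diffusion from $(t_0,y)$ satisfies $\E\beta(\Theta)\ge c_1$.
\end{lemma}

\begin{proof}
Choose $\theta_*$ and $\eta>0$ such that $\beta=1$ on $[\theta_*-2\eta,\theta_*+2\eta]$. Choose a compact interval $S\subset(z,0)$ whose interior contains the support of $\beta$ and $[-1,-\rho^2/32]$. Let $N\ge1$ and $t_\pm:=1\pm N\eps$.

By \eqref{mart} and \eqref{grad}, the increment of the martingale $b(s,Y_s)$ over $[t_+,t_0]$, or over $[0,t_-]$, has second moment at most
\[
C\nu\int_{N\eps}^\infty r^{-4}\dd r\le CN^{-3}.
\]
Fix $N$ large. Chebyshev's inequality then gives the following two facts.

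\begin{itemize}
\item[(a)] With probability at least $1/2$, we have $b(t_+,Y_{t_+})\in S$. In that case $|Y_{t_+}|\le C\eps^2$ by Lemma~\ref{conf}.
\item[(b)] If $|b(t_-,y')-\theta_*|\le\eta$, then the backward diffusion from $(t_-,y')$ has $\beta(\Theta)=1$ with probability at least $1/2$.
\end{itemize}

For $t\in[t_-,t_+]$, choose $y_*(t)$ with $b(t,y_*(t))=\theta_*$. By Lemma~\ref{conf}, both $|y_*(t)|$ and the value of $f+g$ there are at most $C\eps^2$. By \eqref{grad}, the hypothesis in (b) holds whenever $|y'-y_*(t_-)|\le\eta\eps^2/2$. Again by \eqref{grad}, $f+g\le C(\eps^2+|y|)$ on $[t_-,t_+]\times\R$. Since $P_0'(1)=Q'(1)=0$, we obtain on this strip
\[
|v|\le C|t-1|+C(f+g)\le C(\eps+|y|).
\]

Consider $Z_r:=\eps^{-2}Y_{t_+-\eps r}$ for $0\le r\le2N$. This diffusion has variance rate $2\sigma$, and its drift is bounded by $C(1+|Z_r|)$. On the event in (a) it starts in a fixed bounded set. By Girsanov's theorem, it ends in the interval of radius $\eta/2$ around $\eps^{-2}y_*(t_-)$ with probability bounded below. The Markov property, together with (a) and (b), completes the proof.
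\end{proof}

\subsection{The state before the second focusing time}

For $t\ge t_0$ we replace $y$ by the variable
\[
a:=\frac{y}{(t-1)^2}-\tau_1(t)+K_1 .
\]
From now on we regard all functions as functions of $(t,a)$. Identity \eqref{id} becomes
\begin{equation}\label{ida}
a=b+(t-2)h-(\tau_1-K_1)\bar f+(\tau_2-K_2)g+\frac{q}{(t-1)^2}.
\end{equation}
Recall that $\tau_i(t_0)-K_i=\omega$.

\begin{proposition}\label{state}
At time $t_0$ the following hold as $\nu\to0$.
\begin{itemize}
\item[(i)] Let $\lambda\in(0,1)$. The points $a$ where $f=\lambda$ converge to $\omega(F^{-1}(\lambda)+\lambda-1)$. The points where $g=\lambda$ converge to $\mu+\omega(F^{-1}(\lambda)+\lambda)$.
\item[(ii)] Uniformly in $|a|\le3/4$,
\begin{equation}\label{ineq}
q=o(1),\qquad
c_1\delta\Bigl(-b-\frac{\rho^2}{32}\Bigr)_+-o(1)\le\iota h\le\delta\bar f+o(1).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
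By \eqref{mart} and \eqref{grad}, the backward diffusion from any point $(t_0,a)$ satisfies
\begin{equation}\label{keep}
\E|\phi_0(\Theta)-\phi(t_0,a)|^2\le C\nu,\qquad \phi=q,f,g .
\end{equation}

(i) Where $f=\lambda$, estimate \eqref{keep} shows that $\Theta\to\omega F^{-1}(\lambda)$ in probability. By \eqref{mart} and \eqref{keep}, we get $b\to\omega F^{-1}(\lambda)$ and $h,g,q\to0$. Now apply \eqref{ida}. Where $g=\lambda$, we have $\Theta\to\mu+\omega F^{-1}(\lambda)$ and $\bar f\to0$, and we conclude in the same way.

(ii) Suppose that $q\le-\eta<0$ at some points with $|a|\le3/4$, along a sequence $\nu\to0$. By \eqref{keep}, $\Theta<z$ with probability tending to one. Hence $b\le-1+o(1)$, and \eqref{ida} gives $a\le-1+\rho+\omega+o(1)$. This is impossible. Similarly, $q\ge\eta>0$ would give $\Theta>2$ and $a\ge2-\rho-\omega-o(1)$. Thus $q=o(1)$.

It follows from \eqref{keep} that the distance from $\Theta$ to $[z,2]$ tends to zero in probability. Since $\bar h_0$ vanishes on $[z,\infty)$,
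\[
\iota h=\delta\,\E\beta(\Theta)+o(1).
\]
The upper bound in \eqref{ineq} follows from $\beta\le1-f_0$. By \eqref{ida}, we have $b\ge-1$ for $|a|\le3/4$ and small $\nu$. So the lower bound follows from Lemma~\ref{mix}.
\end{proof}

\section{The second focusing time: Amplification of the signal}

Let
\[
m(t):=\int_\R(f-g)(t,a)\dd a\ge0,\qquad I:=[2+\rho/2,\,2+\rho].
\]
Before time $2$, the quantity $m$ is the distance between the two shocks. In this section we prove that its later values detect the sign $\iota$ in \eqref{signal}.

\begin{theorem}\label{switch}
For all sufficiently small $\delta>0$,
\[
\liminf_{\nu\to0}\,\min_{I}m\ge\frac{\rho^2}{8}\quad\text{if }\iota=-1,
\qquad
\limsup_{\nu\to0}\,\max_{I}m\le\frac{\rho^2}{32}\quad\text{if }\iota=+1 .
\]
\end{theorem}

\subsection{The two fronts}

Let $|t-2|\le\rho$, and put $\kappa_i:=-\tau_i'$ and $\bar m:=(\tau_1+\tau_2)/2$. Direct computation gives
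\begin{equation}\label{kappa}
1\le\frac{\kappa_i(t)}{2-t}\le10\quad(t\ne2),\qquad
\tfrac12(t-2)^2\le\bar m(t)\le5(t-2)^2 .
\end{equation}
In the variable $a$, passive scalars solve $\p_t\phi+V\p_a\phi=\tilde\nu\,\p_a^2\phi$, where $\tilde\nu:=\nu\sigma/(t-1)^4$ and $V:=\D a$. Applying $\D$ to \eqref{ida}, we find
\begin{equation}\label{V}
V=h+\kappa_1\bar f-\kappa_2g-\frac{2q}{(t-1)^3}.
\end{equation}
Since $v$ is bounded by an absolute constant, the definition of $a$ also gives $|V|\le C_0(1+|a|)$ with an absolute constant $C_0$. We now fix $\rho$ so that $C_0\rho\le1/100$.

With this choice, a forward or backward diffusion started in $\{|a|\le1/2\}$ moves by less than $1/16$ during $[t_0,2+\rho]$, with probability tending to one. Its moments are bounded, and $|q|\le C(1+|a|)$ by \eqref{ida}. Therefore (P1), Jensen's inequality and Proposition~\ref{state} imply that
\begin{equation}\label{region}
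\text{\eqref{ineq} holds uniformly for }t_0\le t\le2+\rho,\ |a|\le1/2 .
\end{equation}

Define the probability measures and their means
\[
\pi_1:=\p_af\dd a,\qquad \pi_2:=\p_ag\dd a,\qquad \xi_i(t):=\int a\dd\pi_i .
\]
Then $m=\xi_2-\xi_1$. By (P2) and the bound on $v$, the second moments of $\pi_i$ are bounded. By Proposition~\ref{state}(i) and the choice of $\rho$,
\begin{equation}\label{tail}
\int_{|a|>1/8}(1+|a|)\dd\pi_i=o(1),\qquad t_0\le t\le2+\rho .
\end{equation}
Integrating the limits in Proposition~\ref{state}(i) over $\lambda$, we obtain
\begin{equation}\label{tuned}
\xi_1(t_0)\le\omega+o(1),\qquad m(t_0)=\mu+\omega+o(1)=\bar m(t_0)+o(1).
\end{equation}

The overlap of the two fronts is measured by
\[
J(t):=\int g\dd\pi_1=\int\bar f\dd\pi_2 .
\]
Note that $\int f\dd\pi_1=\int g\dd\pi_2=1/2$. For every $a$ we have
\begin{equation}\label{J}
0\le J\le\bar f(a)+g(a),\qquad \tfrac12-J\ge\tfrac12(f-g)^2(a).
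\end{equation}
The first bound follows by splitting $\int g\dd\pi_1$ at $a$. For the second, monotonicity gives
\[
\tfrac12-J=\int(f-g)\dd\pi_1\ge\int_{-\infty}^a\bigl(f-g(a)\bigr)_+\dd\pi_1=\tfrac12(f-g)^2(a).
\]

By (P2), $\xi_i'=\int V\dd\pi_i$. Hence \eqref{V}, \eqref{region} and \eqref{tail} yield
\begin{align}
\xi_1'&=\tfrac12\kappa_1-\kappa_2J+\iota\Sigma_1+o(1),\label{xi}\\
m'&=\bar m'+(\kappa_1+\kappa_2)J-\iota\Sigma_1+\iota\Sigma_2+o(1),\label{m}
\end{align}
where $\Sigma_i:=\int\iota h\dd\pi_i$ satisfy
\begin{equation}\label{Sigma}
-o(1)\le\Sigma_1\le\tfrac12\delta+o(1),\qquad -o(1)\le\Sigma_2\le\delta J+o(1).
\end{equation}

The next lemma shows that each front becomes sharp and stays sharp until shortly before time $2$. Put
\[
t_\delta:=2-2\delta,\qquad k(t):=\tfrac12(2-t)-\delta,\qquad
\ell(t):=\Bigl(4\omega-\int_{t_0}^tk(s)\dd s\Bigr)_+ .
\]
On $[t_0,t_\delta]$ we have $k\ge0$, and $\ell=0$ on $[2-\rho/2,t_\delta]$.

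\begin{lemma}\label{sharp}
For $t\in[t_0,t_\delta]$, $\eta>0$ and $i=1,2$, we have $\pi_i\{|a-\xi_i|>\ell+\eta\}\to0$ as $\nu\to0$.
\end{lemma}

\begin{proof}
Let $\phi:=\bar f$ if $i=1$ and $\phi:=1-g$ if $i=2$, so that $\pi_i=-\p_a\phi\dd a$. Let $-1/2\le a<a'\le1/2$. By \eqref{kappa}, \eqref{V}, \eqref{region} and the monotonicity of $f$ and $g$,
\[
V(a')-V(a)\le-(2-t)\bigl(\phi(a)-\phi(a')\bigr)+\delta+o(1).
\]
Set
\[
\Phi(t,r):=\int(a-\xi_i-r)_+\dd\pi_i=\int_{\xi_i+r}^\infty\phi\dd a,\qquad p:=-\p_r\Phi\in[0,1].
\]
The equation for $\phi$, the formula for $\xi_i'$ and \eqref{tail} give
\begin{align*}
\p_t\Phi-\tilde\nu\,\p_r^2\Phi
&=\iint_{a\le\xi_i+r<a'}\bigl(V(a')-V(a)\bigr)\pi_i(\mathrm da)\pi_i(\mathrm da')\\
&\le-k\,p(1-p)+o(1).
\end{align*}
Here we used that the integral of $\phi(a)-\phi(a')$ over this region equals $p(1-p)/2$.

For $l>0$, let $\Gamma(l,r)$ equal $(l-r)^2/(4l)$ if $|r|\le l$, and $(-r)_+$ otherwise. This function is $C^1$, and
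\[
\p_l\Gamma=(-\p_r\Gamma)(1+\p_r\Gamma)\ge0,\qquad \p_r^2\Gamma\le\frac1{2l}.
\]
By Proposition~\ref{state}(i), at time $t_0$ the measure $\pi_i$ is asymptotically supported in $\{|a-\xi_i|\le2\omega\}$. By convexity, $\Phi(t_0,r)$ is therefore at most $\omega-r/2+o(1)$ for $|r|\le2\omega$, and it equals $(-r)_++o(1)$ for other $r$. Thus
\[
\Phi(t_0,\cdot)\le\Gamma(4\omega,\cdot)+o(1).
\]

Let $l(t):=\max\{\ell(t),\eta/2\}$, so that $l'\ge-k$. The difference $\Phi(t,r)-\Gamma(l(t),r)$ tends to zero as $|r|\to\infty$. At a positive maximum in $r$ we have $p(1-p)=\p_l\Gamma$ and $\p_r^2\Phi\le1/\eta$. Its time derivative there is at most
\[
-(k+l')\p_l\Gamma+o(1)\le o(1).
\]
Hence $\Phi(t,\cdot)\le\Gamma(l(t),\cdot)+o(1)$. Taking $r=\pm l(t)$, we get $\int(|a-\xi_i|-l(t))_+\dd\pi_i\to0$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{switch}}

The functions $\xi_i$ are Lipschitz uniformly in $\nu$. It suffices to argue along a sequence $\nu\to0$ for which they converge uniformly. Denote the limits by $\xi_i^0$, and put $m^0:=\xi_2^0-\xi_1^0\ge0$. Lemma~\ref{sharp} and \eqref{J}, applied at the midpoint of the two fronts, show that
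\begin{equation}\label{sep}
J(t)\to0\qquad\text{if }t\le t_\delta\text{ and }m^0(t)>2\ell(t).
\end{equation}
The proof has three steps.

\medskip\noindent
(\emph{Step} 1). We first show that the signal displaces the left front by an amount of order $\delta$. Precisely, for some $c_2>0$ independent of $\delta$,
\begin{equation}\label{gain}
\liminf_{\nu\to0}\int_{2-\rho/2}^{2-\rho/4}\Sigma_1\dd t\ge c_2\delta .
\end{equation}

On $[t_0,t_\delta]$ we have $\kappa_1+\kappa_2\ge4\delta$. So \eqref{tuned}, \eqref{m} and \eqref{Sigma} give $m^0\ge\bar m-\delta$ there. In particular,
\begin{equation}\label{early}
m^0\ge\frac{\rho^2}{32}-\delta>8\omega\ge2\ell\qquad\text{on }[t_0,2-\rho/4].
\end{equation}

Fix $t\in[2-\rho/2,2-\rho/4]$, and put $D:=\tau_1(t_0)-\tau_1(t)$. Then $D\ge3\rho^2/8$ by \eqref{kappa}, and $\tau_1(t)-K_1=\omega-D$. By \eqref{tuned} and \eqref{xi},
\[
\xi_1^0(t)\le\omega+D/2+\delta .
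\]
For $\lambda\in(0,1)$, let $a(\lambda)$ be a point where $\bar f=\lambda$. By Lemma~\ref{sharp} and \eqref{early}, $a(\lambda)\to\xi_1^0(t)$ and $g(a(\lambda))\to0$. Identity \eqref{ida} and \eqref{region} now give
\[
\limsup_{\nu\to0}b(t,a(\lambda))\le D\bigl(\tfrac12-\lambda\bigr)+2\omega+2\delta\le-\frac{\rho^2}{16}
\qquad\text{if }\lambda\ge\tfrac34 .
\]
For these $\lambda$, we obtain $\liminf\iota h(t,a(\lambda))\ge c_1\delta\rho^2/32$ from \eqref{region}. For the other $\lambda$ the lower limit is nonnegative. Since $\Sigma_1=\int_0^1\iota h(t,a(\lambda))\dd\lambda$, Fatou's lemma proves \eqref{gain} with $c_2:=c_1\rho^3/512$.

\medskip\noindent
(\emph{Step} 2). Let $\iota=-1$. We show that the middle state survives. By \eqref{tuned}, \eqref{m}, \eqref{Sigma} and \eqref{gain}, we have $m^0(t_\delta)\ge c_2\delta$. Let $a_*$ be the midpoint of $\xi_1^0(t_\delta)$ and $\xi_2^0(t_\delta)$, and consider the passive scalar
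\[
G:=\bar f+g\in[0,1].
\]
By Lemma~\ref{sharp}, $G(t_\delta,\cdot)\to0$ uniformly on $\{|a-a_*|\le c_2\delta/3\}$.

For $t_\delta\le t\le2$ and $|a|\le1/2$, we have $|V|\le C\delta+o(1)$. During this time interval a backward diffusion thus moves by at most $C\delta^2+o(1)$, with probability tending to one. For small $\delta$ it follows that
\begin{equation}\label{G2}
G(2,\cdot)\to0\quad\text{uniformly on }\{|a-a_*|\le r_0\},\qquad r_0:=c_2\delta/4 .
\end{equation}

For $2\le t\le2+\rho$, put $\gamma(t):=\max_{2\le s\le t}G(s,a_*)$. In this range $-10\rho\le\kappa_i\le0$. By \eqref{V}, \eqref{region} and monotonicity, for $2\le s\le t$ and $|a|\le1/2$,
\begin{align*}
V(s,a)&\le|\kappa_2|\,g(s,a_*)+o(1)\le\gamma(t)+o(1)&&\text{if }a\le a_*,\\
V(s,a)&\ge-(\delta+|\kappa_1|)\bar f(s,a_*)-o(1)\ge-\gamma(t)-o(1)&&\text{if }a\ge a_* .
\end{align*}
So the drift $-V$ of the backward diffusion $Y$ from $(t,a_*)$, written in the variable $a$, satisfies
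\[
-2(a-a_*)V\le|a-a_*|^2+\gamma(t)^2+o(1).
\]
The region $|a|>1/2$ contributes $o(1)$ to the expectations. It\^o's formula and Gronwall's inequality give $\E|Y_2-a_*|^2\le\gamma(t)^2+o(1)$. By \eqref{mart}, \eqref{G2} and Chebyshev's inequality,
\[
\gamma(t)\le\frac{\gamma(t)^2}{r_0^2}+o(1),\qquad 2\le t\le2+\rho .
\]
The function $\gamma$ is continuous and $\gamma(2)\to0$. Hence $\gamma(2+\rho)\to0$.

By \eqref{J}, $J\to0$ uniformly on $[2,2+\rho]$. Integrating \eqref{m} from time $2$ and using \eqref{Sigma} and \eqref{kappa}, we conclude that
\[
m^0(t)\ge\bar m(t)\ge\rho^2/8,\qquad t\in I .
\]

\medskip\noindent
(\emph{Step} 3). Let $\iota=+1$. We show that the middle state is lost. By \eqref{sep} and \eqref{early}, $J\to0$ on $[t_0,2-\rho/4]$. Therefore \eqref{tuned}, \eqref{m}, \eqref{Sigma} and \eqref{gain} give
\[
m^0(2-\rho/4)\le\bar m(2-\rho/4)-c_2\delta .
\]
On any subinterval of $[2-\rho/4,t_\delta]$ where $m^0>0$, the function $m^0-\bar m$ is nonincreasing, by \eqref{sep} and \eqref{m}. Since $\bar m$ decreases, $m^0$ cannot leave zero once it has reached it. Thus
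\[
m^0\le(\bar m-c_2\delta)_+\qquad\text{on }[2-\rho/4,t_\delta].
\]

Let $r:=\sqrt{c_2\delta}/5$. For small $\delta$ we have $2\delta\le r\le\rho/8$, and \eqref{kappa} shows that $m^0=0$ on $[2-2r,2-r]$. Integrate \eqref{m} over this interval. Since $\bar m'=-(\kappa_1+\kappa_2)/2$ and $J\le1/2$, we get from \eqref{Sigma}
\[
\int_{2-2r}^{2-r}(\kappa_1+\kappa_2)\bigl(\tfrac12-J\bigr)\dd t\le\tfrac12\delta r+o(1).
\]

The function $M(t):=\sup_a(f-g)(t,a)$ is nonincreasing by (P1). By \eqref{J} and \eqref{kappa}, the left-hand side above is at least $r^2M(2)^2$. Hence
\[
M(2)^2\le\frac{\delta}{2r}+o(1)=\frac52\sqrt{\delta/c_2}+o(1).
\]
Finally, \eqref{tail} gives $m(t)\le M(2)+o(1)$ for $t\in I$. Since $c_2$ does not depend on $\delta$, we obtain $m^0\le\rho^2/32$ on $I$ when $\delta$ is small enough. \qed

\section{Multi-dimensional Burgers equation: Nonexistence of the inviscid limit}

We can now state the main result. Recall that $I=[2+\rho/2,2+\rho]$.

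\begin{theorem}\label{main}
Let $d\ge3$, and let $(\nu_k)$ be any sequence of positive numbers tending to zero. There exist $\varphi\in C_c^\infty(\R^d;\R^d)$, $\Psi\in C_c^\infty(I\times\R^d;\R^d)$ and two subsequences $(\nu_k')$, $(\nu_k'')$ of $(\nu_k)$ such that the solutions of \eqref{B} with initial value $\varphi$ satisfy
\begin{equation}\label{gap}
\int_{\R^d}\bigl(u^{\nu_k'}-u^{\nu_k''}\bigr)(t,x)\cdot\Psi(t,x)\dd x\ge1
\qquad\text{for all }t\in I\text{ and all }k .
\end{equation}
In particular, for every $t\in I$, the sequence $u^{\nu_k}(t)$ does not converge in the sense of distributions on $\R^d$. Nor does $u^{\nu_k}$ converge in the sense of distributions on $(0,3)\times\R^d$.
\end{theorem}

\begin{remark}
(i) The function $\lambda u^\nu(\lambda t,x)$ solves \eqref{B} with viscosity $\lambda\nu$. So the inviscid limit also fails for $\lambda\varphi$, for every $\lambda>0$, and no smallness condition prevents the phenomenon.

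(ii) The failure is not caused by a lack of compactness. The plane wave $w$ constructed below has bounded total variation, uniformly in $\nu$. Hence, for each $t\in I$, the family $u^\nu(t)$ is precompact in $L^1$ on the support of $\Psi(t)$ as $\nu\to0$, and it has distinct strong limit points there.

(iii) By \eqref{FK} and dominated convergence, for each $t\in I$ the law of $X_t$ has no zero-noise limit for a set of starting points $x$ of positive Lebesgue measure.

(iv) The proof does not cover $d=2$, real analytic data or fractional viscosity.
\end{remark}

\subsection{Passage to compactly supported data}

The solution of Lemma~\ref{plane} grows linearly in $x$. Cutting it off needs some care, since errors may be amplified by a factor $e^{C/\nu}$. For $d>3$ we extend $\tilde u$, $w$ and $A$ by zero components, with no dependence on $x_4,\dots,x_d$.

\begin{lemma}\label{local}
Let $w(0)\in C_b^\infty(\R;\R^3)$, and let $\tilde u^\nu$ be given by Lemma~\ref{plane}. For every $R_0>0$ there is $\varphi\in C_c^\infty(\R^d;\R^d)$ such that
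\[
\lim_{\nu\to0}\ \sup_{0\le t\le3,\ |x|\le R_0}|u^\nu(t,x)-\tilde u^\nu(t,x)|=0 .
\]
\end{lemma}

\begin{proof}
Since $A$ is nilpotent, the matrices $\mathrm{Id}+sA$ have uniformly bounded inverses for $0\le s\le3$. Choose $\chi\in C_c^\infty(\R^d;[0,1])$, equal to one on the unit ball, with $\sup|x||\nabla\chi(x)|$ small. A cutoff varying slowly in $\log|x|$ has this property. Then, for $0\le t\le3$, the map $x\mapsto x+t\chi(x)Ax$ has invertible derivative and is the identity outside a compact set. So it is a diffeomorphism.

The method of characteristics therefore gives a smooth compactly supported solution $U_1$ of the inviscid equation on $[0,3]$, with $U_1(0,x)=\chi(x)Ax$ and $U_1(t,0)=0$. For $R\ge1$, set
\[
U(t,x):=R\,U_1(t,x/R),\qquad \varphi(x):=\chi(x/R)\bigl(Ax+w(0,x_1)\bigr).
\]
In the rest of the proof the constants do not depend on $R$. We have $|\nabla U|+|\Delta U|\le C$ and $|U|\le C|x|$.

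Let $\mathcal L:=\p_t+u^\nu\cdot\nabla-\nu\Delta$. Then
\[
\mathcal L(u^\nu-U)=-(u^\nu-U)\cdot\nabla U+\nu\Delta U,\qquad
|(u^\nu-U)(0)|\le\|w(0)\|_\infty .
\]
The maximum principle gives $|u^\nu-U|\le C$, and so $|u^\nu(t,x)|\le C(1+|x|)$. By Gronwall's inequality, the process in \eqref{FK} with $|x|\le R_0$ satisfies
\[
|X_t|\le C\Bigl(1+R_0+\sqrt\nu\,\sup_{s\le3}|W_s|\Bigr).
\]

On the other hand, $|\nabla\tilde u^\nu|\le C/\nu$ by (P3), and
\[
\mathcal L(u^\nu-\tilde u^\nu)=-(u^\nu-\tilde u^\nu)\cdot\nabla\tilde u^\nu .
\]
The initial difference vanishes for $|x|\le R$ and is bounded by $C(1+|x|)$. For large $R$ and $|x|\le R_0$, the Feynman--Kac formula and the Gaussian tail of $\sup_{s\le3}|W_s|$ give
\[
|u^\nu-\tilde u^\nu|(t,x)
\le Ce^{C/\nu}\,\E\bigl[(1+|X_t|)\mathbf 1_{\{|X_t|>R\}}\bigr]
\le Ce^{(C-cR^2)/\nu},
\]
with some $c>0$. It remains to fix $R$ so that $cR^2>C$.
\end{proof}

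\subsection{Proof of Theorem \ref{main}}

The proof has three steps.

\medskip\noindent
(\emph{Step} 1). We express $m$, up to a small error, through $w$ alone. Let $\Lambda$ be the linear functional on polynomials of degree at most three such that
\[
\Lambda P_0=\Lambda Q=0,\qquad \Lambda P_1=1,\qquad \Lambda P_2=-1 .
\]
Choose $\psi\in C_c^\infty((-1/2,1/2))$ with $\psi=1$ on $[-1/4,1/4]$. For any solution $w$ of \eqref{red} and $t\in I$, define
\[
\mathcal M(t):=\int_\R\psi(a)\,\Lambda\Bigl(y+\sum_{j=1}^3w_j\,(\zeta^j-t^j)\Bigr)\dd a ,
\]
where $\Lambda$ acts in the variable $\zeta$. This is an affine functional of $w(t)$, continuous for the supremum norm.

For the solutions of Sections 3 and 4, the polynomial in parentheses is $\Pi$, by \eqref{id} and \eqref{Pi}. Thus the integrand is $\psi\,(f-g+q\,\Lambda1)$. By \eqref{region} and \eqref{tail}, $\mathcal M=m+o(1)$ uniformly on $I$. So Theorem~\ref{switch} also holds with $\mathcal M$ in place of $m$.

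\medskip\noindent
(\emph{Step} 2). We construct initial values $w^n(0)$ of the form \eqref{signal}, with sign $\iota=(-1)^n$ and with $\delta$ small enough for Theorem~\ref{switch}. Start with any such value for $n=1$.

Suppose that $w^n(0)$ has been constructed from an admissible triple $(z,q_0,h_0)$ with bump $\beta$. By Step 1, we can choose a term $\nu_{k_n}\le1$ of the given sequence, with $k_n$ larger than all previously chosen indices, such that at this viscosity
\begin{equation}\label{alt}
\min_I\mathcal M>\frac{\rho^2}{9}\quad\text{if $n$ is odd},\qquad
\max_I\mathcal M<\frac{\rho^2}{18}\quad\text{if $n$ is even}.
\end{equation}
By \eqref{stab}, there is $\eta_n\in(0,1)$ such that \eqref{alt} still holds at this viscosity for all initial values within distance $\eta_n$ of $w^n(0)$ in the supremum norm.

Choose $z'\in(z,-1)$ to the right of the support of $\beta$. Let $\vartheta$ be a smooth nondecreasing function which is constant near $-\infty$, negative on $(-\infty,z')$ and zero on $[z',\infty)$. For every $\eta>0$, the triple
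\[
(z',\,q_0+\eta\vartheta,\,h_0)
\]
is neutral. Add to $h_0$ a new signal $(-1)^{n+1}\delta'\beta'$, where $\beta'$ is supported in $(z',-1)$ and is chosen as in Section 3. This defines $w^{n+1}(0)$.

As $\eta,\delta'\to0$, the function $w^{n+1}(0)$ tends to $w^n(0)$ uniformly together with all derivatives, because $y_0'$ is bounded below. We choose first $\eta$ and then $\delta'$ so small that Theorem~\ref{switch} applies to $w^{n+1}(0)$ and
\[
\|w^{n+1}(0)-w^n(0)\|_{C_b^n}\le2^{-n-1}\min\{\eta_1,\dots,\eta_n\}.
\]

The sequence $w^n(0)$ converges in $C_b^\infty$. Its limit $w(0)$ is within distance $\eta_n$ of $w^n(0)$ for every $n$. Hence the solution of \eqref{red} with this single initial value satisfies \eqref{alt} at viscosity $\nu_{k_n}$, for every $n$.

\medskip\noindent
(\emph{Step} 3). Let $\tilde u^\nu$ be the corresponding solution from Lemma~\ref{plane}. By \eqref{uw}, $w$ is an affine function of $\tilde u^\nu$, with coefficients that are smooth in $(t,x)$ and independent of $\nu$. For fixed $x_2,\dots,x_d$ we have $\dd a=(t-1)^{-2}\dd x_1$. Multiply the definition of $\mathcal M$ by a test function of $(x_2,\dots,x_d)$ with integral one, and integrate. This gives
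\[
\mathcal M(t)=\int_{\R^d}\tilde u^\nu(t,x)\cdot\Psi(t,x)\dd x+e(t),\qquad t\in I,
\]
where $\Psi\in C_c^\infty(I\times\R^d;\R^d)$ and the function $e$ do not depend on $\nu$.

Apply Lemma~\ref{local} with $R_0$ so large that $\Psi$ is supported in $\{|x|\le R_0\}$. Let $(\nu_k')$ and $(\nu_k'')$ consist of the terms $\nu_{k_n}$ with $n$ odd and even, respectively. By \eqref{alt}, the left-hand side of \eqref{gap} is at least $\rho^2/18-o(1)$, uniformly on $I$. Discarding finitely many terms and multiplying $\Psi$ by a constant, we obtain \eqref{gap}.

The assertion for fixed $t$ follows at once. For the space-time assertion, multiply \eqref{gap} by a nonzero nonnegative test function of $t$ supported in the interior of $I$, and integrate. \qed

\begin{thebibliography}{99}

\bibitem{BK} J. Bec and K. Khanin (2007). Burgers turbulence. \emph{Phys. Rep.} \textbf{447} 1--66.

\bibitem{BB} S. Bianchini and A. Bressan (2005). Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.} \textbf{161} 223--342.

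\bibitem{Br} A. Bressan (2003). An ill posed Cauchy problem for a hyperbolic system in two space dimensions. \emph{Rend. Sem. Mat. Univ. Padova} \textbf{110} 103--117.

\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella (2024). Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.} \textbf{23}.

\bibitem{CCS} M. Colombo, G. Crippa and M. Sorella (2023). Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE} \textbf{9}, Paper No. 21.

\bibitem{CC} A. D. D. Craik and W. O. Criminale (1986). Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations. \emph{Proc. Roy. Soc. London Ser. A} \textbf{406} 13--26.

\bibitem{ED} G. L. Eyink and T. D. Drivas (2015). Spontaneous stochasticity and anomalous dissipation for Burgers equation. \emph{J. Stat. Phys.} \textbf{158} 386--432.

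\bibitem{Fr} M. Freidlin (1985). \emph{Functional Integration and Partial Differential Equations}. Princeton Univ. Press, Princeton.

\bibitem{Ho} E. Hopf (1950). The partial differential equation $u_t+uu_x=\mu u_{xx}$. \emph{Comm. Pure Appl. Math.} \textbf{3} 201--230.

\bibitem{HT} L. Huysmans and E. S. Titi (2025). Non-uniqueness and inadmissibility of the vanishing viscosity limit of the passive scalar transport equation. \emph{J. Math. Pures Appl.} \textbf{198}.

\bibitem{KNS} A. Kiselev, F. Nazarov and R. Shterenberg (2008). Blow up and regularity for fractal Burgers equation. \emph{Dyn. Partial Differ. Equ.} \textbf{5} 211--240.

\bibitem{Kr} S. N. Kruzhkov (1970). First order quasilinear equations in several independent variables. \emph{Math. USSR Sb.} \textbf{10} 217--243.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva (1968). \emph{Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., Providence.

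\bibitem{Zh} X. Zhang (2012). Stochastic functional differential equations driven by L\'evy processes and quasi-linear partial integro-differential equations. \emph{Ann. Appl. Probab.} \textbf{22} 2505--2538.

\bibitem{Zh2} X. Zhang (2011). $L^p$-maximal regularity of nonlocal parabolic equation and applications. arXiv:1109.0816.

\end{thebibliography}

\end{document}
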